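\documentclass[a4paper,12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\F}{\mathbb{F}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\PP}{\mathbf{P}}
\renewcommand{\H}{\operatorname{H}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\SB}{\operatorname{SB}}
\newcommand{\cores}{\operatorname{cores}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\bideg}{\operatorname{bideg}}
\newcommand{\Norm}{\operatorname{N}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\numberwithin{equation}{section}

\title{Five-fold Massey products in Galois cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a $5$-Massey product in the mod-$2$ Galois cohomology of a field can be defined without vanishing. Examples exist over any ground field of characteristic $\neq 2$. Since the Massey Vanishing Conjecture modulo $2$ holds for all fields in lengths $3$ and $4$, this determines the first length in which it fails, and answers a question of Min\'a\v{c}, T\^an and Tho. The obstruction is a congruence modulo $8$ for the intersection number of two branch divisors on a surface.
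\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a field, with absolute Galois group $G_F$, and let $p$ be a prime. One way to distinguish $G_F$ from a general profinite group is to ask which tuples of characters $G_F\to\F_p$ occur on the near-diagonal of a unipotent representation. Massey products measure the obstruction. The \emph{Massey Vanishing Conjecture} of Min\'a\v{c} and T\^an \cite{MT1,MT2} predicts that for $n\geq 3$, an $n$-Massey product of elements of $\H^1(G_F,\F_p)$ contains $0$ as soon as it is non-empty.

For $p=2$ and $n=4$, Guillot, Min\'a\v{c} and Topaz \cite{GMT}, with an appendix by Wittenberg, proved this over number fields. Their theorem was later extended in two directions. Harpaz and Wittenberg \cite{HW} treated all $n$ and $p$ over number fields, and Merkurjev and Scavia \cite{MS1} treated $p=2$, $n=4$ over all fields. We prove that the second extension cannot be pushed to the next length.

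\medskip
\noindent{\sc Main Theorem --} {\em Let $k_0$ be a field of characteristic $\neq 2$. There exist a finitely generated regular extension $F/k_0$ and linearly independent $\chi_1,\dots,\chi_5\in\H^1(G_F,\F_2)$ such that $\langle\chi_1,\dots,\chi_5\rangle$ is non-empty and does not contain $0$.}
\medskip

One may take $k_0=\mathbb{Q}$ or $k_0=\mathbb{C}$, so the failure is not caused by a lack of roots of unity. The theorem shows that $5$ is the least length in which the conjecture fails modulo $2$. We do not decide the lengths $n\geq 6$. A counterexample cannot simply be prolonged, since a defining system for a longer product makes all of its proper consecutive subproducts vanish.

\[ \star\star\star \]

The subject began with the theorem of Hopkins and Wickelgren \cite{HoW} on triple products modulo $2$ over global fields. The case $n=3$ was then settled for all fields and primes by Matzri, Efrat--Matzri and Min\'a\v{c}--T\^an \cite{Ma,EM,MT1,MT2}. For odd $p$, Min\'a\v{c}, T\^an and Tho \cite{MTT} recently disproved the conjecture in length $4$. They ask whether every defined five-fold product modulo $2$ vanishes \cite[\S1.3]{MTT}. Our theorem gives a negative answer.

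The paper \cite{MTT} is the closest to ours, and we take its general plan. One works on a product of two Severi--Brauer varieties, determines the bidegrees of certain branch divisors from a descent obstruction, and computes their intersection in two ways. Degree arguments on Severi--Brauer varieties had been used earlier by Merkurjev and Scavia \cite{MS2,MS3} to produce four-fold products which are not defined.

Three things change for $p=2$ and $n=5$. The algebras have exponent $4$. The two divisors are defined only after the middle character has been killed. Finally, their common components need not split over an extension of the constant field, so they cannot be discarded by counting Galois orbits. We control them by means of a biquaternion division algebra.

\[ \star\star\star \]

\subsection{Basic notation}
All fields have characteristic $\neq2$, and $\bar F$ is a separable closure of $F$. We write $\chi_a$ for the Kummer character of $a\in F^\times$, and $(a,b)=\chi_a\cup\chi_b\in\H^2(F,\F_2)=\Br(F)[2]$. Elements of $F^\times$ are \emph{independent} if they are linearly independent modulo squares. The Severi--Brauer variety of a central simple algebra $A$ is $\SB(A)$. We use the same letter for an algebra and its Brauer class.

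\subsection{Massey products}
Let $\U=\U_6(\F_2)$ be the group of upper unitriangular $6\times 6$ matrices, and let $\bar\U$ be its quotient by the centre. For $a,b,c,d,e\in F^\times$, a {\bf solution} is a continuous homomorphism $\rho\colon G_F\to\U$ with
\[ (\rho_{12},\rho_{23},\rho_{34},\rho_{45},\rho_{56})=(\chi_a,\chi_b,\chi_c,\chi_d,\chi_e). \]
A {\bf defining system} is a continuous homomorphism $G_F\to\bar\U$ with the same near-diagonal. By Dwyer \cite{Dw}, the product $\langle a,b,c,d,e\rangle$ is {\bf defined} (non-empty) if and only if there is a defining system, and it {\bf vanishes} (contains $0$) if and only if there is a solution.

\subsection{Main results}
If $a,b,d,e\in k^\times$ are independent, we put $\tilde k=k(\sqrt a,\sqrt b,\sqrt d,\sqrt e)$ and identify $\operatorname{Gal}(\tilde k/k)$ with $\F_2^4$ through $(\chi_a,\chi_b,\chi_d,\chi_e)$. We shall need the fixed fields $\tilde k^\tau$ for $\tau$ in
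\[ \Sigma=\{1000,\ 1101,\ 1111,\ 1011,\ 0001\}. \]

\begin{maintheorem}\label{thm-criterion}
Let $K$ be a field containing a primitive $8$-th root of unity, let $a,b,c,d,e\in K^\times$ be independent, and let $A,A'$ be central simple $K$-algebras of degree $4$. Assume the following.
\begin{enumerate}
\item One has $2A=(a,b)$ and $2A'=(d,e)$, and these two classes are linearly independent over $\F_2$.
\item Over each of $K(\sqrt{ac},\sqrt d)$ and $K(\sqrt{ce},\sqrt b)$, a relation $iA+jA'=0$ forces $i$ and $j$ to be even.
\item There is a separable extension $k/K(\sqrt c)$, in which $a,b,d,e$ remain independent, such that:
\begin{enumerate}
\item $(a,e)_k=0$, and $A_k$, $A'_k$ have index at most $2$;
\item $A_k+(b,d)_k$ has index $4$;
\item for no $\tau\in\Sigma$ does $\tilde k^\tau$ split both $A$ and $A'$.
\end{enumerate}
\end{enumerate}
Then $\langle a,b,c,d,e\rangle$ does not vanish over $F=K(\SB(A)\times\SB(A'))$.
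\end{maintheorem}

\begin{maintheorem}\label{thm-existence}
Let $k_0$ contain a primitive $8$-th root of unity. There are data as in Theorem~\ref{thm-criterion}, with $K$ finitely generated over $k_0$, for which $\langle a,b,c,d,e\rangle$ is defined over $F$.
\end{maintheorem}

{\em Organization of the paper.} Section~\ref{sec-prelim} collects preliminaries. The congruence on surfaces is proved in \S\ref{sec-congruence}, and Theorem~\ref{thm-criterion} is deduced from it in \S\ref{sec-nonvanishing}. Defining systems are constructed in \S\ref{sec-defining}. Theorem~\ref{thm-existence} and the Main Theorem are proved in \S\ref{sec-construction}.

\section{Preliminaries}\label{sec-prelim}

\subsection{The group $\U_6(\F_2)$}\label{subsec-group}
We denote the five near-diagonal entries of $h\in\U$ by $h_a,\dots,h_e$, and we let $N$ be the subgroup on which they all vanish. The following functions of $g$ are homomorphisms $N\to\F_2$:
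\[ x_1=g_{13}+g_{14},\quad x_2=g_{14},\quad y_1=g_{36},\quad y_2=g_{36}+g_{46},\quad u=g_{24},\quad w=g_{35},\quad r=g_{25}. \]
Conjugation by $h\in\U$ preserves $u$ and $w$, and acts by
\begin{equation}\label{eq-conj}
x_i\mapsto x_i+h_au+h_c(x_1+x_2),\qquad y_i\mapsto y_i+h_ew+h_c(y_1+y_2).
\end{equation}

\begin{lem}\label{lem-commute}
Let $g\in N$ commute with $h\in\U$. Unless otherwise indicated, the seven functions above are evaluated at $g$.
\begin{enumerate}
\item One has $(x_1+x_2)h_c=uh_a$, \ $uh_d=wh_b$, and $(y_1+y_2)h_c=wh_e$.
\item If $u=w=0$, then
\[ x_1h_{35}+x_2(h_{35}+h_d)=rh_a,\qquad y_1(h_{24}+h_b)+y_2h_{24}=rh_e. \]
\item If $h\in N$, then $(x_1+x_2)(g)\,w(h)=(x_1+x_2)(h)\,w(g)$, and
\[ x_1(g)y_1(h)+x_1(h)y_1(g)=x_2(g)y_2(h)+x_2(h)y_2(g). \]
\end{enumerate}
\end{lem}

\begin{proof}
Compare the entries of $gh$ and $hg$. Positions $(1,4)$, $(2,5)$, $(3,6)$ give (1). Positions $(1,5)$ and $(2,6)$ give
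\[ g_{13}h_{35}+g_{14}h_d=h_ag_{25}+h_{13}g_{35},\qquad g_{24}h_{46}+g_{25}h_e=h_bg_{36}+h_{24}g_{46}, \]
whence (2) and the first part of (3). For $h\in N$, position $(1,6)$ says that
\[ g_{13}h_{36}+g_{14}h_{46}=x_1(g)y_1(h)+x_2(g)y_2(h) \]
is symmetric in $g$ and $h$.
\end{proof}

The last identity of the Lemma is the only place where the top-right corner of $\U$ will be used.

Consider the automorphism of $\U$ obtained by inverting, transposing along the anti-diagonal, and conjugating by the elementary matrix in position $(3,4)$. It reverses the near-diagonal and exchanges $x_i$ with $y_i$ and $u$ with $w$. The words ``by symmetry'' refer to this automorphism. Note that $\Sigma$ is stable under reversal.

\subsection{Inertia}\label{subsec-inertia}
Let $k$ contain a primitive $8$-th root of unity, let $Z$ be a regular integral $k$-variety, and let $\rho$ be a solution over $k(Z)$ for elements $a,\dots,e$ of $k^\times$. For a prime divisor $E$ of $Z$, choose a decomposition group $G_E$, that is, the absolute Galois group of the henselization of $k(Z)$ at $E$. Ramification is tame, so the image of inertia is cyclic. We choose a generator $g_E$, which lies in $N$. Since $\U$ has exponent $8$ and $\mu_8\subset k$, the element $g_E$ is central in $\rho(G_E)$. Thus Lemma~\ref{lem-commute} applies to $g_E$ and every $h\in\rho(G_E)$. For instance, if it gives $h_d=rh_a$, then $da^r$ is a square in $k(E)$.

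Suppose that $Z$ is a surface, that the branch locus lies in a divisor with strict normal crossings, and that two components $E,E'$ of this divisor meet at $P$. Restrict $\rho$ to the fraction field of the henselian local ring at $P$. By Abhyankar's lemma \cite[XIII, \S5]{SGA1}, we may choose $g_E$ and $g_{E'}$ in the centre of the image. Lemma~\ref{lem-commute} then applies to every element of $\langle g_E,g_{E'}\rangle$, and yields relations among $a,\dots,e$ modulo squares in $k(P)$.

\subsection{Severi--Brauer varieties}
We use three classical facts.

\smallskip
(B1) For a smooth projective geometrically integral $K$-variety $Z$, there is an exact sequence
\[ \Pic(Z)\to\Pic(Z_{\bar K})^{G_K}\xrightarrow{\ \partial\ }\Br(K)\to\Br(K(Z)), \]
compatible with extensions of $K$. If $Z=\prod\SB(A_i)$, then $\partial$ sends the class of multidegree $(n_i)$ to $\sum n_iA_i$, up to a global sign. In particular the kernel of the last map is then generated by the $A_i$. See \cite[\S5.4]{GS}.

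\smallskip
(B2) The index of $\theta\in\Br(K)$ over the function field of $\prod\SB(A_i)$ is the greatest common divisor of the indices of the classes $\theta+\sum n_iA_i$ \cite{SV}.

\smallskip
(B3) If $\theta\in\Br(K)$ and $q,q'\in K^\times$ are independent, then $\theta+(X,q)+(X',q')$ has index divisible by $4$ over the rational function field $K(X,X')$. This follows from two applications of the index formula over a complete discretely valued field \cite[Theorem 5.15]{JW}.

\section{The fundamental congruence}\label{sec-congruence}

In this section $k$ contains a primitive $8$-th root of unity, the elements $a,b,d,e\in k^\times$ are independent, and $(a,e)_k=0$. Let $S$ be a regular, projective, geometrically integral surface over $k$. Degrees and intersection numbers are taken over $k$. We assume:
\begin{enumerate}
\item[(S1)] for $\tau\in\Sigma$, the surface $S_{\tilde k^\tau}$ has no closed point of odd degree over $\tilde k^\tau$;
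\item[(S2)] a closed point of $S$ whose residue field splits $(b,d)$ has degree divisible by $4$.
\end{enumerate}
Both properties pass to blow-ups of $S$.

Let $\rho$ be a solution for $(a,b,1,d,e)$ over $k(S)$, so that $h_c=0$ throughout. Let $D_x$ be the sum of the prime divisors $E$ with $u(g_E)=0$ and $x_1(g_E)=1$. Let $D_y$ be the sum of those with $w(g_E)=0$ and $y_1(g_E)=1$. By \eqref{eq-conj}, these conditions do not depend on the choice of $g_E$.

\begin{thm}\label{thm-congruence}
One has $D_x\cdot D_y\equiv0\pmod 8$.
\end{thm}

The rest of the section contains the proof.

\begin{lem}\label{lem-degrees}
Every closed point $P$ of $S$ has even degree. If one of $d,ad,b,be$ is a square in $k(P)$, then $4\mid\deg P$. If both members of one of the pairs
\[ \{b,d\},\ \{b,e\},\ \{be,d\},\ \{ae,abd\},\ \{be,ad\},\ \{ae,bd\},\ \{b,ad\},\ \{a,d\} \]
are squares in $k(P)$, then $8\mid\deg P$.
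\end{lem}

\begin{proof}
The eight biquadratic fields are fixed by $1000$, $1000$, $1101$, $1101$, $1111$, $1111$, $1011$, $0001$ respectively. If $k\subset l\subset k(P)$ and $l\subset\tilde k^\tau$ for some $\tau\in\Sigma$, then $[k(P):l]$ is even by (S1).
\end{proof}

\subsection{Blowing up}

\begin{lem}\label{lem-blowup}
The class of $D_x\cdot D_y$ modulo $8$ is unchanged when $S$ is replaced by its blow-up at a closed point $P$.
\end{lem}

\begin{proof}
Let $\pi$ be the blow-up, with exceptional curve $E_0$. The new divisors have the form $\pi^*D_x-\mu E_0$ and $\pi^*D_y-\mu'E_0$. We must show that $8\mid\mu\mu'\deg P$. Consider the following conditions in $k(P)^\times/k(P)^{\times2}$:
\[ \mathrm{(L1)}\ d\in\langle a\rangle,\qquad \mathrm{(L2)}\ bd,e\in\langle a\rangle,\qquad \mathrm{(R1)}\ b\in\langle e\rangle,\qquad \mathrm{(R2)}\ bd,a\in\langle e\rangle. \]

We claim that $\mu$ is even if (L1) and (L2) both fail. Let $P'$ be any point above $P$ on $S'=S_{k(\sqrt a)}$, and let $E$ be a prime divisor of $S'$ with $u(g_E)=1$. By Lemma~\ref{lem-commute}(1), the function field of $E$ contains $\sqrt d$, or it contains both $\sqrt{bd}$ and $\sqrt e$. In either case it contains the square root of a constant which is not a square in $k(P')=k(P)(\sqrt a)$. In the corresponding \'etale double cover of $S'$, the divisor $E$ splits into two conjugate components, whereas $P'$ has a single preimage. Hence $\mult_{P'}E$ is even.

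Over $k(S')$, the cochain $\rho_{13}+\rho_{14}$ is a character, say $\chi_B$. The order of $B$ along a prime divisor $E$ is congruent to $x_1(g_E)$ modulo $2$. The order of $B$ along the exceptional curve above $P'$ is therefore
\[ \sum_E\mult_{P'}(E)\ord_E(B)\equiv\mult_P D_x\pmod 2. \]
This holds for every $P'$, so $x_1(g_{E_0})\equiv\mult_PD_x$ for every choice of $g_{E_0}$. Conjugating by an element with $h_a=1$, we deduce from \eqref{eq-conj} that $u(g_{E_0})=0$. Thus $E_0$ belongs to the new $D_x$ exactly when $\mult_PD_x$ is odd, which proves the claim. By symmetry, $\mu'$ is even if (R1) and (R2) both fail.

The degree of $P$ is always even, and each of the four conditions makes it divisible by $4$. It remains to see that $8\mid\deg P$ when an (L) and an (R) hold together. For (L1) and (R1), this is Lemma~\ref{lem-degrees}. For (L2) and (R2), the element $ae$ and one of $bd,abd$ are squares, and the Lemma applies again. In the two other cases, $k(P)$ contains a subfield of $\tilde k$ of degree $8$ over $k$.
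\end{proof}

By embedded resolution of curves on surfaces, we may now assume that the branch locus of $\rho$ lies in a divisor with strict normal crossings. In particular its components are regular. Let $M$ be the sum of the common components of $D_x$ and $D_y$.

\subsection{Crossings and common components}

\begin{lem}\label{lem-crossing}
Let $E\subset D_x$ and $E'\subset D_y$ be distinct components, not both in $M$. Then every point $P\in E\cap E'$ has degree divisible by $8$.
\end{lem}

\begin{proof}
Choose $g=g_E$ and $g'=g_{E'}$ at $P$ as in \S\ref{subsec-inertia}. We know that $u(g)=w(g')=0$. If $w(g)=1$, then $b$ and $e$ are squares in $k(P)$, by Lemma~\ref{lem-commute}(1). If $u(g')=1$, then $a$ and $d$ are squares. Both cases are covered by Lemma~\ref{lem-degrees}.

So we may assume that $u=w=0$ on $I=\langle g,g'\rangle$. We have $x_1(g)y_1(g')=1$. We also have $x_1(g')y_1(g)=0$, because $E$ and $E'$ are not both in $M$. By Lemma~\ref{lem-commute}(3), neither $x_2$ nor $y_2$ vanishes on $I$. As $I$ is not the union of two proper subgroups, it contains an element with $x_1=x_2=1$, and an element with $y_1=y_2=1$. By Lemma~\ref{lem-commute}(2), one of $d,ad$ and one of $b,be$ are squares in $k(P)$. We conclude by Lemma~\ref{lem-degrees}.
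\end{proof}

It follows that $D_x\cdot D_y\equiv M\cdot M \pmod 8$, and that
\[ E\cdot D_x\equiv E\cdot M\equiv E\cdot D_y\pmod 8 \]
for each component $E$ of $M$. The next Lemma therefore completes the proof of Theorem~\ref{thm-congruence}.

\begin{lem}
For each component $E$ of $M$, one has $8\mid E\cdot M$.
\end{lem}

\begin{proof}
At $g_E$ we have $u=w=0$ and $x_1=y_1=1$. Suppose first that $x_2=y_2=1$. By Lemma~\ref{lem-commute}(2), the elements $da^r$ and $be^r$ are squares in $k(E)$, hence in all residue fields of the regular curve $E$. Every closed point of $E$ then has degree divisible by $8$, and so does every line bundle on $E$.

By symmetry we may now assume that $x_2=0$. Lemma~\ref{lem-commute}(2) gives
\begin{equation}\label{eq-35}
\rho_{35}=r\chi_a\quad\text{on }G_E.
\end{equation}

\emph{Step 1: every closed point of $E$ has degree divisible by $4$.} If $y_2=1$, then $be^r$ is a square in $k(E)$, and Lemma~\ref{lem-degrees} applies. If $y_2=0$, then $\rho_{24}=\chi_b+r\chi_e$ on $G_E$. The coboundaries of $\rho_{13}$, $\rho_{46}$, $\rho_{25}$ are respectively
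\[ \chi_a\cup\chi_b,\qquad \chi_d\cup\chi_e,\qquad \chi_b\cup\rho_{35}+\rho_{24}\cup\chi_d. \]
It follows that $(b,d)=0$ in $\H^2(G_E,\F_2)$, hence over $k(E)$. Since $E$ is regular, $(b,d)$ splits at all of its closed points, and (S2) applies.

\emph{Step 2: the number $E\cdot D_y$ is twice the degree of a zero-cycle on $E$.} Since $(a,e)_k=0$, there is a cochain $\varepsilon$ on $G_k$ with coboundary $\chi_a\cup\chi_e$. The coboundary of $\psi=\rho_{36}+r\varepsilon$ is $(\rho_{35}+r\chi_a)\cup\chi_e$. By \eqref{eq-35}, the restriction of $\psi$ to $G_E$ is a character. It is ramified, as $y_1=1$. It therefore equals $\chi_f$ for some $f\in k(S)^\times$ with $\ord_Ef=1$. The divisor $\Delta=\dv f-D_y$ does not involve $E$.

On $S'=S_{k(\sqrt e)}$ the cochain $\psi$ is globally a character, say $\chi_C$. As $\varepsilon$ vanishes on inertia, we have $\dv C\equiv D_y+W\pmod 2$, where the components of $W$ satisfy $w=1$. These components do not meet the preimage of $E$, by the first part of Lemma~\ref{lem-commute}(3).

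Let $E'$ be the component above $E$ determined by $G_E$. Then $f/C$ is a square in the henselization at $E'$. Hence $f=Cz^2v$ with $z,v\in k(S')^\times$, where $v$ is a unit at $E'$ with residue $1$. On $S'$ we get
\[ \Delta=\dv v+W+2Z \]
for some divisor $Z$ not involving $E'$. The first two terms restrict to the zero divisor on $E'$, so $\Delta|_{E'}$ has even coefficients. Since $E'\to E$ is \'etale and surjective, so does $\Delta|_E$. Finally $E\cdot D_y=-\deg(\Delta|_E)$.

The two steps show that $8\mid E\cdot D_y$.
\end{proof}

\section{Products of two Severi--Brauer varieties}\label{sec-nonvanishing}

We now prove Theorem~\ref{thm-criterion}. Put $Y=\SB(A)\times\SB(A')$, and suppose that a solution $\rho$ exists over $F=K(Y)$.

\subsection{Bidegrees}
The geometric Galois group is mapped into $N$. Each prime divisor $E$ of $Y_{\bar K}=\PP^3\times\PP^3$ thus has well-defined values $x_i,y_i,u,w$, and $G_K$ transforms them according to \eqref{eq-conj}. The stabilizer of $E$ in $G_K$ is the image of a decomposition group, so it satisfies the relations of Lemma~\ref{lem-commute}(1). We use brackets for the sum of all prime divisors subject to given conditions, and we put
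\[ D_x=[u=0,\ x_1=1],\qquad D_y=[w=0,\ y_1=1]. \]
These two divisors are defined over $K(\sqrt c)$.

\begin{lem}\label{lem-bidegree}
One has $\bideg D_x\equiv(2,0)$ and $\bideg D_y\equiv(0,2)$ modulo $4$.
\end{lem}

\begin{proof}
By symmetry it suffices to treat $D_x$. By hypothesis (1), the relation $iA+jA'=0$ holds only when $4$ divides $i$ and $j$. By (B1), every divisor defined over $K$ has bidegree divisible by $4$.

Let $D=[x_1+x_2=1]$, which is defined over $K$. Over $F(\sqrt a)$ we have $\rho_{13}=\chi_B$ for some $B$. Its norm to $F$ has the form $bz^2$ with $z\in F^\times$, by \cite[Lemma 2.2]{GMT}. Write $\dv B=D+2Z$ on $Y_{K(\sqrt a)}$, and let $\alpha$ generate $\operatorname{Gal}(K(\sqrt a)/K)$. Then
\[ Z-\alpha Z=\dv(B/z),\qquad \Norm_{F(\sqrt a)/F}(B/z)=b. \]
This says that $\partial[Z]=(a,b)=2A$. Hence $\bideg Z\equiv(2,0)\pmod4$, and
\begin{equation}\label{eq-D}
\bideg D\equiv(4,0)\pmod 8.
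\end{equation}

Next we show that $T=[x_1+x_2=1,\ u=1]$ has bidegree divisible by $8$. On the stabilizer of a component of $T$, we have
\[ \chi_a=\chi_c,\qquad \chi_d=w\chi_b,\qquad w\chi_e=(y_1+y_2)\chi_c. \]
If $w=1$, these are three independent relations, and the cardinality of the orbit is divisible by $8$. If $w=0$, the sum of the orbit consists of four conjugate divisors defined over $K(\sqrt{ac},\sqrt d)$. Their common bidegree is even, by hypothesis (2) and (B1).

Finally, an element of $G_K$ which moves $\sqrt c$ carries $D_x$ to $D_x'=[u=0,\ x_2=1]$. We have
\[ D_x+D_x'=D-T+2\,[u=0,\ x_1=x_2=1], \]
and the divisor in brackets is defined over $K$. With \eqref{eq-D}, this gives $2\bideg D_x\equiv(4,0)\pmod 8$.
\end{proof}

\subsection{Restriction to a surface}
Let $k$ be as in hypothesis (3). The variety of lines in $\SB(A_k)$ is a twisted Grassmannian. It has a $k$-point because $A_k$ has index at most $2$, so it is $k$-rational. The same holds for $A'$. Let $k'$ be the function field of the product of these two varieties of lines. Since $k'/k$ is purely transcendental, hypothesis (3) also holds for $k'$.

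Let $S$ be the product of the two generic lines. It is a form of $\PP^1\times\PP^1$ over $k'$. Every residue field of $S$ splits $A$ and $A'$. Thus (3c) gives (S1), and (3b) gives (S2).

The surface $S$ is the generic fibre of the universal family of products of lines, and this family is smooth over $Y_k$. So $S$ dominates $Y_k$, and a prime divisor of $S$ either dominates $Y_k$ or lies above a prime divisor with ramification index $1$. Consequently $\rho$ restricts to a solution over $k'(S)$, and the divisors attached to it in \S\ref{sec-congruence} are the pull-backs of $D_x$ and $D_y$. Pulling back preserves bidegrees. By Lemma~\ref{lem-bidegree}, the intersection number is congruent to $4$ modulo $8$. This contradicts Theorem~\ref{thm-congruence}, and proves Theorem~\ref{thm-criterion}. \qed

\section{Defining systems}\label{sec-defining}

The next result shows that, under suitable conditions, only two constant Brauer classes obstruct the existence of a defining system once $A$ and $A'$ are split.

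\begin{prop}\label{prop-defining}
Let $L=K(\sqrt c)$ be a quadratic extension, and let $a,e\in K^\times$. Let $\beta,\delta\in L^\times$ be non-squares with norms $b,d$, such that $\cores_{L/K}(\beta,\delta)=0$. Let $A,A'\in\Br(K)$ be such that
\[ A_L=(a,\beta),\qquad A_{L(\sqrt\delta)}=0,\qquad A'_L=(\delta,e),\qquad A'_{L(\sqrt\beta)}=0. \]
Then there exist $\eta,\eta'\in\Br(K)[2]$ with the following property. The product $\langle a,b,c,d,e\rangle$ is defined over any extension $F/K$ which splits $A$ and $A'$, and over which
\[ \eta=\cores(\kappa,\delta),\qquad \eta'=\cores(\nu,\beta) \]
for some $\kappa,\nu\in(L\otimes_KF)^\times$.
\end{prop}

\begin{proof}
Let $J$ be the self-dual permutation $\F_2$-module on the two $K$-embeddings of $L$ in $\bar K$. Shapiro's lemma identifies $\H^i(K,J)$ with $\H^i(L,\F_2)$, and the cup product for the pairing $J\times J\to\F_2$ with the corestriction of the usual one. Since $\cores(\beta,\delta)=0$, there is a representation $W$ of $G_K$, of dimension $4$, with block form
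\[ \begin{pmatrix}1&\chi_\beta&*\\0&J&\chi_\delta\\0&0&1\end{pmatrix}. \]
In a triangular basis its near-diagonal is $(\chi_b,\chi_c,\chi_d)$. Adding a first row with leading entry $\chi_a$ amounts to lifting $\chi_a$ along the quotient map $W^*\to\F_2$. Adding a last column with final entry $\chi_e$ amounts to lifting $\chi_e$ along $W\to\F_2$. Two such lifts together form a defining system. The two problems are exchanged by duality, so we only treat the first.

Let $V$ be the kernel of $W^*\to\F_2$. It is an extension
\begin{equation}\label{eq-V}
0\to\F_2\to V\to J\to0
\end{equation}
with class $\chi_\delta$. The obstruction $o\in\H^2(K,V)$ to lifting $\chi_a$ has image $(a,\beta)$ in $\H^2(K,J)=\Br(L)[2]$.

Put $E=L(\sqrt\delta)$. The four vectors of $V$ lying above the two basis vectors of $J$ form the $G_K$-set of embeddings of $E$. They span $V$, and their sum is zero. Hence
\[ V=\mu_2(E\otimes\bar K)/\mu_2=T[2],\qquad\text{where } T=(E\otimes\bar K)^\times/\bar K^\times, \]
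and the map $V\to J$ is induced by $\Norm_{E/L}$. The class $A$ lies in $\Br(E/K)=\H^1(K,T)$. Let $o_A\in\H^2(K,V)$ be its image under the connecting map for squaring on $T$. This class vanishes over any field which splits $A$.

We claim that $o_A$ has image $A_L$ in $\H^2(K,J)$. Represent $A$ by a cocycle $z$ with values in $\bar K^\times$. Since $E$ splits $A$, we can write $z=(\mathrm d v)^2$ for a $1$-cochain $v$ with values in $(E\otimes\bar K)^\times$. Then $\mathrm dv=\zeta\sqrt z$, where $\sqrt z$ takes values in $\bar K^\times$ and $\zeta^2=1$. The cochain $\zeta$ represents $o_A$. Taking norms, we find $\mathrm d(\Norm_{E/L}v)=\Norm_{E/L}(\zeta)\,z$. So $\Norm_{E/L}(\zeta)$ represents $-A_L=A_L$, as claimed.

It follows that $o-o_A$ is the image of some $\eta\in\H^2(K,\F_2)$. The connecting map of \eqref{eq-V} is $\chi_\kappa\mapsto\cores(\kappa,\delta)$. Over a field $F$ as in the statement, both $o_A$ and the image of $\eta$ vanish, hence so does $o$.
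\end{proof}

\section{The counterexample}\label{sec-construction}

We assume until \S\ref{subsec-main} that $k_0$ contains a primitive $8$-th root of unity. We impose the conditions of Proposition~\ref{prop-defining} generically, in two stages, and check the hypotheses of Theorem~\ref{thm-criterion}.

\subsection{The first stage}
Consider the rational function field
\[ L_0=k_0(\gamma,a,e,\beta_1,\beta_2,\delta_1,\delta_2,s_1,s_2,t_1,t_2). \]
Let $\sigma$ be the involution which sends $\gamma$ to $-\gamma$, fixes $a$ and $e$, and exchanges the indices $1$ and $2$. Put
\[ K_0=L_0^\sigma,\qquad b=\beta_1\beta_2,\qquad c=\gamma^2,\qquad d=\delta_1\delta_2. \]
The elements $a,b,c,d,e$ are independent in $K_0$, and so in any regular extension of $K_0$. We shall use freely that the symbols formed from pairs of distinct indeterminates are linearly independent, as one sees by taking residues.

Let $\lambda=\cores_{L_0/K_0}(\beta_1,\delta_1)$, and define classes in $\Br(L_0)$ by
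\[ \theta_1=(a,b),\quad\theta_2=(d,e),\quad\theta_3=(a,\beta_1)+(\delta_1,s_1),\quad\theta_4=(\delta_1,e)+(t_1,\beta_1). \]
Writing $R_{L_0/K_0}$ for the Weil restriction, and $z,z'$ for new indeterminates, we put
\[ Z=\SB(\lambda)\times\prod_{j=1}^4R_{L_0/K_0}\SB(\theta_j),\qquad K_1=K_0(Z)(z,z'),\qquad L_1=K_1(\gamma). \]
Over $L_0$, the variety $Z$ is the product of the Severi--Brauer varieties of the $\theta_j$, of the $\sigma\theta_j$, and of $\lambda_{L_0}=(\beta_1,\delta_1)+(\beta_2,\delta_2)$.

\begin{lem}\label{lem-independent}
The classes $(a,b)$ and $(d,e)$ are linearly independent in $\Br(K_1)$.
\end{lem}

\begin{proof}
An invariant class in $\Pic(Z_{\bar K_0})$ has the same degree on conjugate factors. By (B1), a class of $\Br(K_0)$ which dies in $K_1$ restricts over $L_0$ to a combination of $\lambda_{L_0}$ and the $\theta_j+\sigma\theta_j$. The non-zero classes among the latter are
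\[ (a,b)+(\delta_1,s_1)+(\delta_2,s_2)\quad\text{and}\quad(d,e)+(t_1,\beta_1)+(t_2,\beta_2). \]
No non-trivial combination of $(a,b)$ and $(d,e)$ is obtained in this way.
\end{proof}

Let $m$ be the function field of the conic $\SB((a,e))$ over $L_1$.

\begin{lem}\label{lem-m}
Over $m$, the class $(a,\beta_1)+(b,d)$ has index $4$. For $\tau\in\Sigma$, at least one of $(a,\beta_1)$ and $(\delta_1,e)$ is non-zero over $\tilde m^\tau$.
\end{lem}

\begin{proof}
The field $m$ is purely transcendental over the function field of a product of Severi--Brauer varieties over $L_0$. Their classes generate the subgroup $R\subset\Br(L_0)$ spanned by
\begin{equation}\label{eq-R}
(a,b),\quad(d,e),\quad(a,e),\quad\lambda_{L_0},\quad(a,\beta_i)+(\delta_i,s_i),\quad(\delta_i,e)+(t_i,\beta_i)\qquad(i=1,2).
\end{equation}

By (B2), the first statement will follow if every element of $(a,\beta_1)+(b,d)+R$ has index divisible by $4$. Up to symbols $(t_i,\beta_i)$, such an element is $(a,q_0)+(\delta_1,q_1)+(\delta_2,q_2)$, where, up to powers of $e$,
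\[ q_0=\beta_1^{1+n_1}\beta_2^{n_2}b^{n_0},\qquad q_1=b\,\beta_1^{n}s_1^{n_1},\qquad q_2=b\,\beta_2^{n}s_2^{n_2}, \]
with $n,n_0,n_1,n_2\in\{0,1\}$. The elements $q_1,q_2$ are independent unless $n=n_1=n_2=0$. In that case $q_0,q_1$ are independent. Now apply (B3).

For the second statement, let $\tau=(1,i,j,l)$, and consider
\[ \tilde L_0^\tau=L_0\big(\sqrt{ba^i},\sqrt{da^j},\sqrt{ea^l}\big). \]
This is a rational function field, with $a,\beta_1,\delta_1,s_1,s_2,t_1,t_2$ among its indeterminates. Over it the first three classes of \eqref{eq-R} vanish, and
\[ \lambda=(\beta_1,\delta_1)+(\beta_1a^i,\delta_1a^j)=j\,(a,\beta_1)+i\,(a,\delta_1). \]
Any combination involving one of the last four classes is ramified along one of $s_1,s_2,t_1,t_2$. So (B1) shows that $(a,\beta_1)$ is non-zero over $\tilde m^\tau$ unless $(i,j)=(0,1)$. This settles $\tau=1000$, $1101$ and $1111$. Exchanging $a,\beta_i,s_i$ with $e,\delta_i,t_i$, we find that $(\delta_1,e)$ is non-zero for $\tau=0001$ and $1011$.
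\end{proof}

Over $L_0(Z)$ we have $(a,b)=(d,e)=0$, so that $(a,\beta_1)$ and $(\delta_1,e)$ are invariant under $\sigma$. Invariant Brauer classes descend along a cyclic extension. Let $A_0,A_0'\in\Br(K_0(Z))$ be classes which restrict to these two, and put
\[ A=A_0+(c,z),\qquad A'=A_0'+(c,z')\qquad\text{in }\Br(K_1). \]
Then
\[ A_{L_1}=(a,\beta_1)=(\delta_1,s_1),\qquad A'_{L_1}=(\delta_1,e)=(t_1,\beta_1). \]
Thus $A$ and $A'$ are split by the quartic extensions $L_1(\sqrt{\delta_1})$ and $L_1(\sqrt{\beta_1})$ respectively, and we represent them by algebras of degree $4$. Taking corestrictions gives $2A=(a,b)$ and $2A'=(d,e)$. Since $\lambda$ vanishes over $K_1$, Proposition~\ref{prop-defining} applies with $\beta=\beta_1$ and $\delta=\delta_1$. It provides classes $\eta,\eta'\in\Br(K_1)[2]$.

\subsection{The second stage}
Extend $\sigma$ to the rational function field $L_1(\kappa_1,\kappa_2,\nu_1,\nu_2)$ by exchanging indices. The fixed field $K_2$ is purely transcendental over $K_1$. Put
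\[ \xi=\eta+\cores(\kappa_1,\delta_1),\qquad\xi'=\eta'+\cores(\nu_1,\beta_1),\qquad K=K_2(\SB(\xi)\times\SB(\xi')). \]
The extension $K/K_1$ is regular. For an extension $l/K_1$, we write $lK$ for the fraction field of $l\otimes_{K_1}K$.

\begin{lem}\label{lem-second}
If $\beta_1$ and $\delta_1$ are non-squares in $l(\gamma)$, then $\Br(l)\to\Br(lK)$ is injective. Moreover, a class of index $4$ over $m$ still has index $4$ over $mK$.
\end{lem}

\begin{proof}
Over $l(\gamma)(\kappa_1,\kappa_2,\nu_1,\nu_2)$ we have
\[ \xi=\eta+(\kappa_1,\delta_1)+(\kappa_2,\delta_2),\qquad\xi'=\eta'+(\nu_1,\beta_1)+(\nu_2,\beta_2). \]
Each of $\xi$, $\xi'$, $\xi+\xi'$ is ramified along $\kappa_1$ or $\nu_1$, so none of them comes from $\Br(l)$. The first statement follows by (B1). In $m$, the elements $\beta_1,\beta_2,\delta_1,\delta_2$ are independent. By (B3), the sum of any class of $\Br(m)$ with one of $\xi$, $\xi'$, $\xi+\xi'$ has index divisible by $4$. The second statement follows by (B2).
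\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-existence}]
The field $F=K(\SB(A)\times\SB(A'))$ splits $A$, $A'$, $\xi$ and $\xi'$. By Proposition~\ref{prop-defining}, the product $\langle a,b,c,d,e\rangle$ is defined over $F$.

We check the hypotheses of Theorem~\ref{thm-criterion}. The elements $\beta_1$ and $\delta_1$ are non-squares in $\tilde m$, so Lemma~\ref{lem-second} applies to all fields between $K_1$ and $\tilde m$. Hypothesis (1) then follows from Lemma~\ref{lem-independent}.

Over $K_1(\sqrt{ac},\sqrt d)$ and over $K_1(\sqrt{ce},\sqrt b)$, the residues of $iA+jA'$ along $z$ and $z'$ are $c^i$ and $c^j$, and $c$ is a non-square in the residue fields. Together with Lemma~\ref{lem-second}, this gives (2).

For (3), take $k=mK$, which is separable over $K(\sqrt c)$ and regular over $L_0$. Condition (3a) holds by construction. Conditions (3b) and (3c) follow from Lemmas~\ref{lem-m} and~\ref{lem-second}.
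\end{proof}

\subsection{Proof of the Main Theorem}\label{subsec-main}
Now let $k_0$ be any field of characteristic $\neq2$. Theorems~\ref{thm-criterion} and~\ref{thm-existence}, applied over $k_0(\mu_8)$, give an infinite field $F'\supset k_0$ and a defining system $\varphi\colon G_{F'}\to\bar\U$ whose near-diagonal admits no solution.

Let $V$ be a faithful representation of $\bar\U$ over $k_0$, and put $F=k_0(V)^{\bar\U}$. This is a finitely generated regular extension of $k_0$. The extension $k_0(V)/F$ gives a surjection $G_F\to\bar\U$, which is a defining system for five linearly independent characters $\chi_1,\dots,\chi_5$.

Suppose that $\langle\chi_1,\dots,\chi_5\rangle$ vanishes. There is then a dense open subset $O\subset V/\bar\U$ over which $V$ is a $\bar\U$-torsor, and over which the associated $\F_2^5$-torsor lifts to a $\U$-torsor. By versality \cite[Part I, \S5]{GMS}, the $\bar\U$-torsor defined by $\varphi$ is the fibre of $V$ above some point of $O(F')$. Specializing the $\U$-torsor at this point gives a solution over $F'$, which is a contradiction. \qed

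\begin{thebibliography}{99}

\bibitem{Dw} W.~G. Dwyer, \emph{Homology, Massey products and maps between groups}, J. Pure Appl. Algebra 6 (1975), 177--190.

\bibitem{EM} I.~Efrat and E.~Matzri, \emph{Triple Massey products and absolute Galois groups}, J. Eur. Math. Soc. 19 (2017), 3629--3640.

\bibitem{GMS} S.~Garibaldi, A.~Merkurjev and J.-P. Serre, \emph{Cohomological invariants in Galois cohomology}, Univ. Lecture Ser. 28, Amer. Math. Soc., 2003.

\bibitem{GS} P.~Gille and T.~Szamuely, \emph{Central simple algebras and Galois cohomology}, Cambridge Stud. Adv. Math. 101, Cambridge Univ. Press, 2006.

\bibitem{SGA1} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem{GMT} P.~Guillot, J.~Min\'a\v{c} and A.~Topaz, \emph{Four-fold Massey products in Galois cohomology}, with an appendix by O.~Wittenberg, Compos. Math. 154 (2018), 1921--1959.

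\bibitem{HW} Y.~Harpaz and O.~Wittenberg, \emph{The Massey vanishing conjecture for number fields}, Duke Math. J. 172 (2023), 1--41.

\bibitem{HoW} M.~J. Hopkins and K.~G. Wickelgren, \emph{Splitting varieties for triple Massey products}, J. Pure Appl. Algebra 219 (2015), 1304--1319.

\bibitem{JW} B.~Jacob and A.~Wadsworth, \emph{Division algebras over Henselian fields}, J. Algebra 128 (1990), 126--179.

\bibitem{Ma} E.~Matzri, \emph{Triple Massey products in Galois cohomology}, arXiv:1411.4146.

\bibitem{MS1} A.~Merkurjev and F.~Scavia, \emph{The Massey Vanishing Conjecture for fourfold Massey products modulo 2}, arXiv:2301.09290.

\bibitem{MS2} A.~Merkurjev and F.~Scavia, \emph{Degenerate fourfold Massey products over arbitrary fields}, arXiv:2208.13011.

\bibitem{MS3} A.~Merkurjev and F.~Scavia, \emph{Non-formality of Galois cohomology modulo all primes}, arXiv:2309.17004.

\bibitem{MT1} J.~Min\'a\v{c} and N.~D. T\^an, \emph{Triple Massey products and Galois theory}, J. Eur. Math. Soc. 19 (2017), 255--284.

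\bibitem{MT2} J.~Min\'a\v{c} and N.~D. T\^an, \emph{Triple Massey products vanish over all fields}, J. London Math. Soc. 94 (2016), 909--932.

\bibitem{MTT} J.~Min\'a\v{c}, N.~D. T\^an and N.~X. Tho, \emph{Counterexamples to the Massey Vanishing Conjecture for odd primes}, arXiv:2612.45703.

\bibitem{SV} A.~Schofield and M.~Van den Bergh, \emph{The index of a Brauer class on a Brauer--Severi variety}, Trans. Amer. Math. Soc. 333 (1992), 729--739.

\end{thebibliography}
\end{document}
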